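\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\fo}{f^\circ}
\newcommand{\res}{\mathrm{res}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}

\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remarks}[lemma]{Remarks}
\numberwithin{equation}{section}

\title{Linearly full harmonic maps from Riemann surfaces to the 3-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every compact Riemann surface of genus at least two admits linearly full non-conformal harmonic maps into the 3-sphere with arbitrarily large energy. Nothing is assumed about the conformal structure. The maps are obtained from a harmonic map onto a great circle by performing two dressing transforms along a closed geodesic of its Hopf differential.
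\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a compact Riemann surface of genus $g$. A map $f\colon S\to S^3$ is harmonic when it is a critical point of the energy, a condition that involves only the conformal structure of $S$. Its Hopf differential $\langle\partial f,\partial f\rangle$ is then holomorphic, and $f$ is non-conformal when this differential is not identically zero. We call $f$ \emph{linearly full} when its image lies in no great 2-sphere. For $g=0$ there are no linearly full harmonic maps, and for $g=1$ they are described by Hitchin's spectral curves~\cite{hitchin}. In this article we settle the existence question for all remaining surfaces.

\begin{theorem*}
Every compact Riemann surface of genus $g\geq2$ admits a sequence of linearly full non-conformal harmonic maps into $S^3$ whose energies tend to infinity.
\end{theorem*}

Dioos, Van der Veken and Vrancken~\cite{dvv} associated to a non-conformal harmonic map into $S^3$ a sequence of such maps, as well as $H$-surfaces in $\R^3$ and almost complex surfaces in $S^3\times S^3$. Their examples are parametrizations of Clifford tori. In higher genus, the linearly full examples that we know from the literature live on special Riemann surfaces. They include Lawson's minimal surfaces~\cite{lawson}, surfaces built by loop group methods~\cite{hht}, and branched covers of these or of tori. Lemaire's non-holomorphic maps into $S^2$~\cite{lemaire} also use special conformal structures. Bryant's twistor construction~\cite{bryant} applies to every Riemann surface, but it needs the target $S^4$. Eigenvalue and min-max methods~\cite{petrides,ks} work in every conformal class, but they do not prescribe the sphere spanned by the image.

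Our maps are close to a harmonic map onto a great circle, except in a thin layer around a closed curve. The layer is an exact solution, obtained by two of Uhlenbeck's dressing transforms~\cite{uhlenbeck}. One such transform gives a Euclidean analogue of the solitons in~\cite{sv}. We attach the layer by a finite-dimensional reduction of the kind used by Kapouleas~\cite{kapouleas}. Two difficulties arise because the surface is arbitrary: the map onto the circle may be degenerate, and the exponentially small forces on the layer may fail to balance. Both are removed by the choice of the curve.

In Section~\ref{sec:circle} we study harmonic maps to a great circle and produce a supply of curves, using results from Teichm\"uller dynamics. In Section~\ref{sec:transforms} we construct the layer and solve its Jacobi equation. The forces are computed in Section~\ref{sec:linear}, and the theorem is proved in Section~\ref{sec:construction}.

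\section{Harmonic maps to a great circle}
\label{sec:circle}

From now on $g\geq2$. Let $\alpha=d\theta$ be a non-zero real harmonic one-form with periods in $2\pi\Z$. Then $\fo=(e^{i\theta},0)$ is a harmonic map into $S^3\subset\C^2$. We describe nearby maps by pairs $(\vartheta,u)$, writing $f=(\sqrt{1-|u|^2}\,e^{i(\theta+\vartheta)},u)$. The Jacobi equations of $\fo$ are
\[
 \Delta\vartheta=0,\qquad Hu:=\Delta u+|\alpha|^2u=0 .
\]
Multiplied by the area form, $H$ is conformally invariant, so it is a smooth self-adjoint elliptic operator on $S$. Its real kernel $K$ contains $K_0=\operatorname{span}(\cos\theta,\sin\theta)$.

We compute in the flat metric $|\omega|^2$, where $\omega=\alpha+i*\alpha$. In this metric $|\alpha|=1$. A flat coordinate $z=x+iy$ is a local primitive of a fixed unimodular multiple of $\omega$. At a simple zero of $\omega$ we write $z=w^2$, and $Hu=0$ becomes $\Delta_wu+4|w|^2u=0$. Derivatives at a zero always refer to $w$.

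A \emph{cylinder} is a maximal open annulus foliated by closed geodesics. We say that it \emph{joins} two distinct zeros $p$ and $q$ if each boundary component is a single saddle connection, one from $p$ to $p$ and the other from $q$ to $q$. This property persists under small deformations of $(S,\omega)$ and under the action of $GL^+(2,\R)$.

\begin{lemma}
\label{lem:joined}
One can choose $\alpha$ such that the zeros of $\omega$ are simple and any two of them are joined by a cylinder.
\end{lemma}
\begin{proof}
Consider the stratum of holomorphic one-forms with simple zeros. We label the zeros; passing to this finite cover does not affect the following two results. By~\cite{emm}, every $GL^+(2,\R)$-orbit closure is an affine invariant submanifold, and there are countably many of these. In period coordinates such a submanifold is locally a finite union of subspaces defined by real linear equations. By~\cite[Theorem~1.1]{mw}, if it imposes no constraint on the absolute periods, then it is a component of the stratum or of its hyperelliptic locus.

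By countability, a set of forms of positive measure in $H^{1,0}(S)$ has one and the same orbit closure $\mathcal M$. The image in $H^1(S,\C)$ of one of the local subspaces then contains $H^{1,0}(S)$. Being defined over $\R$, it also contains $H^{0,1}(S)$. So $\mathcal M$ is a component of the stratum or of the hyperelliptic locus.

Take a chain of $g$ tori $\C/(\Z+i\Z)$. Cut a short vertical slit centred at $0$ in each of them, and another centred at $i/2$ in all but the first and the last. Glue consecutive tori crosswise along slits. The result has simple zeros, and $z\mapsto-z$ induces a hyperelliptic involution. A horizontal cylinder in the first torus joins two conjugate zeros. If $g\geq3$, a horizontal cylinder in the second torus joins two non-conjugate zeros.

On the stratum the monodromy permutes the zeros arbitrarily, by the uniform position theorem~\cite[Chapter~III]{acgh}. On the hyperelliptic locus the zeros lie over the roots of a polynomial, and moving the roots gives all permutations that preserve the conjugate pairs. Hence each pair of zeros is joined on a non-empty open invariant subset of $\mathcal M$. A form on $S$ whose orbit is dense in $\mathcal M$ therefore has all pairs joined. We perturb it so that its real periods lie in $2\pi\mathbb Q$, and multiply by an integer.
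\end{proof}

We fix such a form $\alpha$ and write $|U|$ for the flat area of a set $U$.

\begin{lemma}
\label{lem:long}
Let $p\neq q$ be zeros. For almost every direction there is a sequence of cylinders $U$ joining $p$ and $q$ whose directions converge to the given one, whose circumferences tend to infinity, and for which $1_U/|U|\to1/|S|$ weak-$*$ in $L^\infty$.
\end{lemma}
\begin{proof}
Choose one cylinder for each pair of zeros, and rotate $\omega$ so that none is horizontal. On a small neighbourhood of this surface in the stratum they persist with bounded holonomy, and their areas and the vertical parts of their holonomies are bounded below. By~\cite[Theorem~1.1]{ce}, the Teichm\"uller geodesic in almost every direction equidistributes in the orbit closure, so it visits this neighbourhood at arbitrarily late times. Pulling back gives cylinders joining $p$ and $q$ whose areas are bounded below, whose circumferences tend to infinity, and whose directions converge to the contracted one. Any weak-$*$ limit of $1_U/|U|$ is invariant under the flow in that direction. For almost every direction this flow is ergodic~\cite{kms}, and then the limit is constant.
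\end{proof}

\begin{lemma}
\label{lem:cases}
The theorem holds for $S$ unless we are in one of the following cases:
\begin{enumerate}
\item[(I)] $K=K_0$;
\item[(II)] some $\varphi\in K$ has non-zero differential at a zero of $\omega$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that (II) fails. For $\varphi\in K$ the functions $\varphi_x$ and $\varphi_y$ are then bounded near the zeros, so they belong to $K$. Thus $\partial_x$ and $\partial_y$ are commuting skew-adjoint operators on $K$. A common eigenfunction is a multiple of $e^{i\theta'}$, where $d\theta'$ is harmonic and $|d\theta'|=|d\theta|$. If (I) fails too, there is one with $d\theta'\neq\pm d\theta$. The maps $(\frac35e^{in\theta},\frac45e^{in\theta'})$, $n\geq1$, are then harmonic, non-conformal and linearly full.
\end{proof}

Let $\varphi_1=\cos\theta$, $\varphi_2=\sin\theta$, $\varphi_3,\dots,\varphi_d$ be a basis of $K$, and let $D$ be a small disc containing no zero. By unique continuation there are real two-forms $E_j$ supported in $D$ with $\int\varphi_iE_j=\delta_{ij}$. Let $G$ be the real symmetric Green function defined by
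\begin{equation}
\label{eq:green}
 HG(\cdot,P)=\delta_P-\sum_j\varphi_j(P)E_j,\qquad\int G(\cdot,P)E_j=0 .
\end{equation}
When both points are near the same zero,
\begin{equation}
\label{eq:hadamard}
 G(w,w')=\frac1{2\pi}J_0(|w^2-w'^2|)\log|w-w'|+G_0(w,w')
\end{equation}
with $G_0$ smooth. Indeed, the Bessel function $J_0(|z-z'|)$ solves $Hu=0$ and its $w$-derivative is divisible by $\bar w-\bar w'$. So $H$, applied to the first term in either variable, gives $\delta$ plus a smooth function. Near a pair of distinct zeros we put $G_0=G$. Define the Hermitian matrix
\[
 C_{pq}=-4\pi\,\partial_{\bar w}\partial_{w'}G_0(q,p),
\]
indexed by the zeros. It is a block of the $S$-matrix of Hillairet and Kokotov~\cite{hk}.

\begin{lemma}
\label{lem:C}
In case (I) the matrix $C$ does not depend on the $E_j$, and $C\bar C=-I$. In particular $\im C_{pq}\neq0$ for some $p\neq q$.
\end{lemma}
\begin{proof}
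The elements of $K_0$ have vanishing differential at the zeros. Hence $u_p=-4\pi\,\partial_{w'}G(\cdot,p)$ solves $Hu_p=0$ away from $p$. It has the pole $1/w$ at $p$, which determines it up to $K_0\otimes\C$. This proves the first claim. At a zero $q$ the equation gives
\[
 u_p=\delta_{pq}\bigl(w^{-1}-\tfrac12w\bar w^2\bigr)+(\text{harmonic polynomial})+O(|w|^4),
\]
where the coefficient of $\bar w$ is $C_{pq}$. Therefore
\[
 2\partial_{\bar z}u_p=\bar w^{-1}\partial_{\bar w}u_p=C_{pq}\bar w^{-1}+c_0+c_1\bar w-\delta_{pq}w+O(|w|^2).
\]
So $2\partial_{\bar z}u_p-\sum_qC_{pq}\bar u_q$ is a bounded solution and lies in $K_0\otimes\C$. Its coefficient of $w$ at a zero $o$ must vanish, which gives $\sum_qC_{pq}\bar C_{qo}=-\delta_{po}$. Taking $o=p$ we get $\sum_qC_{pq}^2=-1$. Since $C_{pp}$ is real, the last claim follows.
\end{proof}

\section{The transforms}
\label{sec:transforms}

We identify $(f_1,f_2)\in S^3$ with $\left(\begin{smallmatrix}f_1&f_2\\-\bar f_2&\bar f_1\end{smallmatrix}\right)\in SU(2)$. For a map $f$, decompose $\frac12f^{-1}df=A'+A''$ into types and put
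\begin{equation}
\label{eq:family}
 \nabla^\lambda=d+(1-\lambda^{-1})A'+(1-\lambda)A'' .
\end{equation}
The curvature is $(\lambda-\lambda^{-1})\tau(f)$, where $\tau(f)=\frac12(dA'-dA'')$. Up to a constant factor, which we ignore, $\tau(f)$ is the left-translated tension field. We write variations of $f$ as $f\xi$ and the corresponding variation of $\tau(f)$ as $\cL\xi$.

Let $f$ be harmonic and $0<|\lambda_1|<1$. Let $\ell$ be a $\nabla^{\lambda_1}$-parallel line bundle with orthogonal projection $\varpi$. Put
\[
 b(\lambda)=\frac{1-\bar\lambda_1}{1-\lambda_1}\,\frac{\lambda-\lambda_1}{1-\bar\lambda_1\lambda},\qquad
 \Gamma(\lambda)=b(\lambda)\varpi+\varpi^\perp,\qquad
 \beta=i\exp\Bigl(i\arg\frac{1+\lambda_1}{1-\lambda_1}\Bigr),
\]
so that $b(1)=1$ and $b(-1)=\beta^2$. The \emph{dressing transform}
\begin{equation}
\label{eq:dress}
 \hat f=f\,(\beta^{-1}\varpi+\beta\varpi^\perp)
\end{equation}
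is harmonic, with family $\hat\nabla^\lambda=\Gamma\nabla^\lambda\Gamma^{-1}$; see~\cite{uhlenbeck}.

We apply this on a flat cylinder $x\in\R/L\Z$, $|y|<h$, with core $\gamma=\{y=0\}$. There $\theta=\re(\bar\nu z)$ with $|\nu|=1$ and $L\re\nu\in2\pi\Z$. The data $L,h,\nu$ range over a compact set. Let $k_1>k_2=k$ be large elements of $2\pi\Z/L$ with bounded difference, and put
\[
 \kappa_j=\sqrt{k_j^2-1},\qquad\lambda_1=(k_1-\kappa_1)\bar\nu,\qquad\lambda_2=(\kappa_2-k_2)\bar\nu .
\]
We write $b_j,\Gamma_j,\beta_j$ for the objects belonging to $\lambda_j$.

The notation $a\lesssim a'$, or $a=\cO(a')$, means $|a|\leq c\,k^ca'$ with $c$ independent of $k$. The symbol $O$ keeps its usual meaning. Estimates in this section hold for any fixed number of derivatives, and norms on the right may involve finitely many more.

The functions $e_\lambda=\exp\frac i2(\bar\nu z/\lambda+\lambda\nu\bar z)$ solve $Hu=0$, and
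\[
 e_{\lambda_1}=e^{ik_1x-\kappa_1y},\qquad e_{\lambda_2}=e^{-ik_2x+\kappa_2y}.
\]
The $\nabla^\lambda$-parallel lines of $\fo$ are $[\zeta:1]$ with $\zeta=te^{-i\theta}e_\lambda$, where $t\in\C\cup\{\infty\}$. They are periodic in $x$ for $\lambda=\lambda_1,\lambda_2$. We call the $x$-frequencies $k_1$ and $-k_2$ \emph{resonant}.

On solutions of $Hu=0$ the operator $\mu=-2i\bar\nu\partial_{\bar z}$ has inverse $-2i\nu\partial_z$, and $\mu e_\lambda=\lambda e_\lambda$. On the two-dimensional space of solutions of frequency $n$ we have
\[
 (1-\bar\lambda_1\mu)(\mu-\lambda_1)=2\nu\lambda_1(k_1-n)\mu,
\]
and likewise for $\lambda_2$ with $-k_2$ in place of $k_1$. So for non-resonant $n$ the operator
\[
 M=\frac{\beta_1\,b_2(\mu)}{\beta_2\,b_1(\mu)}
\]
and its inverse are bounded by a polynomial in $k$ and $n$. Put $\e=\arg(\beta_1/\beta_2)$. Since $\lambda_1-\lambda_2=\bar\nu/k+O(k^{-2})$, we find
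\begin{equation}
\label{eq:Mexp}
 \e=-\frac2k\theta_y+O(k^{-2}),\qquad M=1-\frac2k\partial_y+O\bigl(k^{-2}(1+|n|)^c\bigr)\quad\text{for }|n|\leq k/2 .
\end{equation}
A \emph{tail} is a function of the form
\begin{equation}
\label{eq:tail}
 v=\begin{cases}
 a_1e^{ik_1x-\kappa_1y}+a_2e^{-ik_2x-\kappa_2y},&y>0,\\
 a_1'e^{ik_1x+\kappa_1y}+a_2'e^{-ik_2x+\kappa_2y},&y<0.
 \end{cases}
\end{equation}
In what follows $\pm$ is the sign of $y$, and $U_a=\{|y|\leq a\}$ for a fixed $a<h$. The parameter $t=(t_1,t_2)$ ranges over a fixed compact subset of $(\C\setminus0)^2$.

\begin{proposition}
\label{prop:dress}
There is a smooth map $(f,t)\mapsto\cD(f,t)$, defined for $f\colon U_a\to S^3$ in a ball of radius $k^{-c}$ about $\fo$, with the following properties.
\begin{enumerate}
\item[(a)] $\cD(f,t)$ is harmonic if $f$ is, and the derivatives of $\cD$ of any fixed order are $\cO(1)$.
\item[(b)] $\cD(\fo,t)=(e^{i(\theta\pm\e)},v_t)+\cO(e^{-2k|y|})$ for a tail $v_t$, and this expansion may be differentiated in $t$. The ratios $a_1/t_1$ and $a_2'/t_2$ are independent of $t$ and comparable to $1/k$ in modulus. The products $a_1\bar a_1'$ and $a_2'\bar a_2$ are independent of $t$, and both are asymptotic to $-4\bar\nu^2/k^2$.
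\item[(c)] Let $(\vartheta,u)$ be a Jacobi field of $\fo$ such that $u$ has no resonant part. The derivative of $\cD(\cdot,t)$ at $\fo$ takes it to a Jacobi field which, for $k|y|\geq c\log k$, equals
\[
 \bigl(\vartheta\pm\e'(\vartheta),\,M^{\pm1}u\bigr)+\cO\bigl(e^{-k|y|}\|(\vartheta,u)\|\bigr).
\]
Here $\e'(\vartheta)$ is an $O(1/k)$ multiple of $\int_\gamma\vartheta_y\,dx$.
\end{enumerate}
\end{proposition}
\begin{proof}
(a) For $\fo$ the holonomy around $\gamma$ multiplies $\zeta$ by $\exp\frac i2L(\bar\nu/\lambda+\nu\lambda)$. At $\lambda_j$ this equals $1$ and has derivative comparable to $k^2$. For $|\lambda-\lambda_j|\leq k^{-3}$ the transport along $\gamma$ is bounded, so replacing $\fo$ by $f$ changes the holonomy by $\cO(\|f-\fo\|)$. By the implicit function theorem there is a unique $\tilde\lambda_j$ near $\lambda_j$ for which the holonomy of $f$ fixes the line $[t_j:1]$ at $z=0$.

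Transport this line along $\gamma$, and then along the lines $x=\mathrm{const}$, to obtain a line bundle $\ell_j$. It is parallel if $f$ is harmonic. On each half of the cylinder use the coordinate $\zeta$ or $1/\zeta$ that decays for $\fo$. The transport in $|y|$ is then a Riccati equation whose linear part contracts at a rate close to $\kappa_j$ and whose other coefficients are $\cO(\|f-\fo\|)$. Hence $\ell_j$ and its derivatives in $z,f,t$ are $\cO(1)$. We define $\cD(f,t)$ by applying \eqref{eq:dress} first with $(\tilde\lambda_1,\ell_1)$ and then with $(\tilde\lambda_2,\Gamma_1(\tilde\lambda_2)\ell_2)$. The matrix $\Gamma_1(\tilde\lambda_2)$ has condition number $O(k)$, so (a) follows.

(b) Consider one transform, with $f_2=u$ small and $\ell=[\zeta:1]$ close to $[0:1]$. To first order \eqref{eq:dress} reads
\begin{equation}
\label{eq:up}
 \hat f_1=\beta f_1,\qquad\hat f_2=\beta^{-1}u+(\beta^{-1}-\beta)f_1\zeta .
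\end{equation}
To the same order, $\ell$ is parallel when $\tilde\zeta=f_1\zeta$ satisfies
\begin{equation}
\label{eq:riccati}
\begin{split}
 (-2i\bar\nu\partial_{\bar z}-\lambda_1)\tilde\zeta&=-\tfrac12(1-\lambda_1)(\mu+1)u,\\
 (-2i\nu\partial_z-\lambda_1^{-1})\tilde\zeta&=-\tfrac12(1-\lambda_1^{-1})(\mu^{-1}+1)u .
\end{split}
\end{equation}
The solutions are $\tilde\zeta=\frac{(1-\lambda_1)(1+\mu)}{2(\lambda_1-\mu)}u$ plus multiples of $e_{\lambda_1}$. For this particular solution, \eqref{eq:up} gives $\hat f_2=\beta\,b(\mu)^{-1}u$: both multipliers are M\"obius functions of $\mu$ with a pole at $\lambda_1$, and they agree at $\mu=\pm1$. If instead $\ell$ is close to $[1:0]$, then
\begin{equation}
\label{eq:down}
 \hat f_1=\beta^{-1}f_1,\qquad\hat f_2=\beta u+(\beta^{-1}-\beta)f_1/\bar\zeta,
\end{equation}
and the multiplier is $\beta^{-1}b(\mu)$.

For $y>0$ the first transform is given by \eqref{eq:up} and the second by \eqref{eq:down}; for $y<0$ the roles are reversed. To leading order $\Gamma_1=\operatorname{diag}(1,b_1)$ for $y>0$ and $\Gamma_1=\operatorname{diag}(b_1,1)$ for $y<0$. Using $b_2(1/\bar\lambda_1)^{-1}=\overline{b_2(\lambda_1)}$ and writing $s_j=\beta_j^{-1}-\beta_j$, we obtain the expansion with
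\begin{align*}
 a_1&=s_1\beta_2^{-1}b_2(\lambda_1)\,t_1,& a_1'&=s_1\beta_2\,\overline{b_2(\lambda_1)}/\bar t_1,\\
 a_2&=s_2\beta_1\,\overline{b_1(\lambda_2)}/\bar t_2,& a_2'&=s_2\beta_1^{-1}b_1(\lambda_2)\,t_2 .
\end{align*}
Since $\beta_j\to i$ and $b_2(\lambda_1)\sim-b_1(\lambda_2)\sim\bar\nu/k$, this proves (b).

(c) The off-diagonal entries of the varied holonomy at $\lambda_j$ are resonant Fourier coefficients of $u$ and its derivatives, so they vanish. The diagonal entries depend only on $\int_\gamma\vartheta_y\,dx$. Adding a multiple of $y$ to $\theta$ just changes the period $\nu L$. Hence $\tilde\lambda_j$ varies by $O(1/k)\int_\gamma\vartheta_y\,dx$, and this produces $\e'$.

Normalize $\|(\vartheta,u)\|=1$. In each step, the variation of the small coordinate of the line solves \eqref{eq:riccati}, or its analogue near $[1:0]$, up to an error $\cO(e^{-k|y|})$. Its difference from the particular solution is $\cO(1)$ on $\gamma$ and satisfies an equation in $|y|$ that contracts at the rate $\kappa_j$. So the difference is $\cO(e^{-k|y|})$. The product of the two multipliers is $M^{\pm1}$.
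\end{proof}

The four real derivatives $\partial_t\cD(\fo,t)$ are Jacobi fields of size $\cO(e^{-k|y|})$. Let $\cZ$ be the span of their products with a non-negative cut-off that equals $1$ near $\gamma$ and is supported in $|y|<h/2$. Evaluating (b) at $y=c\log k/k$, with $c$ large, shows that the $L^2$-pairing between $\cZ$ and these four fields has an inverse of norm $\cO(1)$.

\begin{lemma}
\label{lem:local}
Let $a>h/2$ and let $\cL$ be the Jacobi operator of $\cD(\fo,t)$. For every source $\sigma$ on $U_a$ there are $\xi$ and $Z\in\cZ$, depending linearly on $\sigma$, such that $\cL\xi=\sigma-Z$ and $\|\xi\|+\|Z\|\lesssim\|\sigma\|$.
\end{lemma}
\begin{proof}
It suffices to find a space of sources of real codimension at most four on which $\cL$ has a right inverse of norm $\cO(1)$. Indeed, by Green's formula such a source $\sigma_0$ pairs with $\partial_t\cD$ to give $\cO(e^{-ka}\|\sigma_0\|)$. So the space meets $\cZ$ trivially, every $\sigma$ splits as $\sigma_0+Z$, and pairing with $\partial_t\cD$ gives $\|Z\|\lesssim\|\sigma\|$. For $\fo$, the operator $(\Delta,H)$ has a bounded right inverse on all sources on $U_a$. So we only have to show that each of the two transforms raises the codimension by at most two.

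Denote the transform by $f\mapsto\hat f$, its data by $(\lambda_1,\ell)$, and the two Jacobi operators by $\cL$ and $\hat\cL$. We write endomorphisms in blocks with respect to $\ell\oplus\ell^\perp$. Then $\Ad\Gamma$ multiplies the $12$-block by $b$ and the $21$-block by $b^{-1}$. The bundle $\operatorname{Hom}(\ell,\ell^\perp)\cong\ell^{-2}$ of $21$-blocks inherits a flat connection $\nabla$ from $\nabla^{\lambda_1}$. For both transforms it has a parallel section $s$ with $e^{-k|y|}\lesssim|s|\lesssim e^{-k|y|}$.

Vary $f$, $\ell$ and $\lambda_1$ arbitrarily, without keeping $f$ harmonic or $\ell$ parallel. Let $\xi$ and $\hat\xi$ be the variations of $f$ and of the map \eqref{eq:dress}. The variation of $\Gamma\nabla^\lambda\Gamma^{-1}$ has a simple pole at $\lambda_1$. We write the residue as $(\lambda_1^2-1)r$. Up to a constant factor comparable to $1$,
\begin{equation}
\label{eq:r}
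 r=\nabla(\delta\varpi)_{21}+(\delta\nabla^{\lambda_1})_{21},
\end{equation}
where the last term includes the variation of $\lambda_1$. Decompose $r=r'+r''$ into types and put
\[
 \Phi(\lambda)=\frac{\lambda_1r'+\lambda r''}{\lambda-\lambda_1}+\frac{\lambda\bar\lambda_1(r')^*+(r'')^*}{1-\bar\lambda_1\lambda}.
\]
Then $\Phi(0)$ has type $(1,0)$ and $\Phi(\infty)$ has type $(0,1)$. Subtracting $(\lambda-\lambda^{-1})\Phi$ removes the poles at $\lambda_1$ and $1/\bar\lambda_1$, and does not change the values at $\lambda=\pm1$. What remains has the shape of a variation of \eqref{eq:family}, so it is the variation of the family of $\hat f$. Taking curvatures gives, for all $\lambda$,
\begin{equation}
\label{eq:intertwine}
 \Ad\Gamma(\lambda)\,\cL\xi=\hat\cL\hat\xi+d^{\hat\nabla^\lambda}\Phi(\lambda).
\end{equation}

Now let $\hat\sigma$ be given. We first choose $r$ such that the $12$-block of $R(\lambda)=\hat\sigma+d^{\hat\nabla^\lambda}\Phi(\lambda)$ vanishes at $\lambda_1$. This is the equation $d\phi=-\tr(s\hat\sigma)$ for the one-form $\phi=\tr(s\,\Phi(\lambda_1)_{12})$, which determines $r$ algebraically. Impose the two real conditions $\int\tr(s\hat\sigma)=0$. We integrate the non-constant Fourier modes in $x$, and the constant mode in $y$ from the nearer boundary circle. This gives $\phi=\cO(e^{-k|y|}\|\hat\sigma\|)$, and hence $r=\cO(\|\hat\sigma\|)$.

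The rational function $\sigma=\Ad\Gamma(\lambda)^{-1}R(\lambda)$ is regular at $0$ and $\infty$, because of the types of $\Phi(0)$ and $\Phi(\infty)$. It is also regular at $\lambda_1$. For the $12$-block this holds by the choice of $r$, for the $21$-block because of the factor $b$, and for the diagonal because the $12$-block of $\hat\nabla^{\lambda_1}$ vanishes. By reality $\sigma$ is regular at $1/\bar\lambda_1$. So $\sigma=R(1)$ is independent of $\lambda$, and $\sigma=\cO(\|\hat\sigma\|)$.

Suppose that $\sigma$ lies in the space on which $\cL$ is already inverted, and let $\cL\xi=\sigma$. Let $r_0$ be given by \eqref{eq:r} for the variation $\xi$ alone. Comparing the residues at $\lambda_1$ in \eqref{eq:intertwine} and in $\Ad\Gamma\,\sigma=R$ shows that $r-r_0$ is $\nabla$-closed. A variation of $\lambda_1$ adds to $r_0$ a closed form whose period is the $21$-block of the $\lambda$-derivative of the holonomy. For the first transform this derivative was computed in Proposition~\ref{prop:dress}, and for the second it is conjugated by $\Gamma_1(\lambda_2)$. In both cases the inverse of the period is $\cO(1)$. So a variation of $\lambda_1$ of size $\cO(\|\hat\sigma\|)$ makes $r-r_0$ exact. Integrating outwards from $\gamma$, in the direction in which $s$ decays, gives $\delta\varpi=\cO(\|\hat\sigma\|)$ satisfying \eqref{eq:r}. Now \eqref{eq:intertwine} says that $\hat\cL\hat\xi=\hat\sigma$.
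\end{proof}

\section{The linear problem on $S$}
\label{sec:linear}

By Lemma~\ref{lem:cases} we may assume that we are in case (I) or (II). In case (I) choose $p,q$ as in Lemma~\ref{lem:C}. In case (II) let $p$ be a zero at which some element of $K$ has non-zero differential, and let $q$ be any other zero.

Put $K_1=\operatorname{span}(\varphi_3,\dots,\varphi_d)$. For a direction $\partial_x$ consider the form
\begin{equation}
\label{eq:Qinf}
 Q_\infty(\varphi,\varphi')=\frac8{|S|}\int_S(\theta_y^2\,\varphi\varphi'-\varphi_y\varphi'_y)
\end{equation}
on $K$. If $\theta_x=0$, it equals $8|S|^{-1}\int\varphi_x\varphi_x'$, whose null space is $K_0$. We fix a nearby direction for which Lemma~\ref{lem:long} holds and $Q_\infty$ is positive definite on $K_1$. Let $U=\{|y|<h\}$ run through the cylinders of that lemma. They have circumference $L$, with $p$ at $z_p=x_p+ih$ and $q$ at $z_q=x_q-ih$. We take the disc $D$ outside the closure of $U$.

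Since $h\leq|S|/2L$, Dirichlet's theorem gives integers $1\leq n_U\leq L$ such that
\begin{equation}
\label{eq:dirichlet}
 \exp\bigl(2\pi i\,n_U(z_p-z_q)/L\bigr)\to1\qquad(L\to\infty).
\end{equation}
For a large integer $m$ we take $k=k_2=2\pi m/L$ and $k_1=2\pi(m+n_U)/L$. Implicit constants may depend on $U$. We write $o(1)$ for a quantity that tends to zero when first $k\to\infty$ and then $L\to\infty$.

The layer shifts the phase by $2\e$, and we correct $\alpha$ for this. Let $\eta$ be the harmonic form cohomologous to $1_U\,dy/2h$. For small $e$ the cylinder persists in the flat structure of $\alpha-2e\eta$. So $L$, $k_j$ and $\e$ become smooth functions of $e$, and $\e$ is $O(1/m)$ in $C^1$. Hence the equation $e=\e$ has a small solution. From now on $z,L,h,\nu,H$ and the zeros refer to the form $\alpha-2\e\eta$, and $\theta=\re(\bar\nu z)$ on the cylinder. We write $H_\infty$ for the original operator and keep $K$, $\varphi_j$ and $E_j$. On $S\setminus\gamma$ the new form has a primitive $\Theta$ modulo $2\pi$, which equals $\theta\pm\e$ on the two halves of $U$.

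By Proposition~\ref{prop:dress}(c), the layer imposes the \emph{transmission condition} $u_+=M^2u_-$ on the non-resonant parts of the solutions $u_\pm$ on the two sides of $\gamma$. We encode it as a perturbation of $H$. Write a solution on the cylinder as $v^\uparrow+v^\downarrow$. Here $v^\uparrow$ collects the exponentials that increase with $y$, except in finitely many fixed low Fourier modes, which include all oscillating ones and are put entirely into $v^\downarrow$. Let $v^\flat$ be $v^\downarrow$ for $y>0$ and $-v^\uparrow$ for $y<0$.

For $\tilde u\in W^{2,2}(S)$ let $\tilde u_\gamma$ be the formal solution with the same non-resonant Cauchy data on $\gamma$. Let $\chi$ be a cut-off equal to $1$ for $|y|\leq0.9h$ and to $0$ for $|y|\geq0.95h$. Define
\[
 N\tilde u=(1-M^{-2})\tilde u_\gamma^\uparrow+(M^2-1)\tilde u_\gamma^\downarrow,\qquad
 T\tilde u=H\tilde u+[H,\chi](N\tilde u)^\flat .
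\]
Then $u=\tilde u+\chi(N\tilde u)^\flat$ satisfies $Hu=T\tilde u$ on $S\setminus\gamma$. If $T\tilde u$ vanishes near $\gamma$, then $u$ satisfies the transmission condition and its resonant part has no jump.

\begin{lemma}
\label{lem:T}
Let $L$ and then $k$ be large. For every $\sigma\in L^2(S)$ there is a unique $\tilde u$ such that $T\tilde u-\sigma\in\operatorname{span}_\C(E_1,E_2)$ and $\int\tilde uE_1=\int\tilde uE_2=0$. In case (I) the solution operator is bounded uniformly in $k$. In case (II), after division by $k$, it converges in norm to
\[
 \sigma\mapsto\sum_{i,j\geq3}Q^{ij}\Bigl(\int\sigma\varphi_i\Bigr)\varphi_j .
\]
Here $(Q^{ij})$ is the inverse matrix of a real symmetric form $Q$ on $K_1$, and $Q/L\to Q_\infty$ as $L\to\infty$.
\end{lemma}
\begin{proof}
On the support of $d\chi$, the frequency $n$ of $(N\tilde u)^\flat$ is damped by a factor $O(e^{-0.9h|n|})$. So \eqref{eq:Mexp} shows that $k(T-H_\infty)$ converges in norm to an operator $T_1\colon W^{2,2}\to L^2$. Moreover $kN\to-4\partial_y$ on each frequency, and the potential changes by $8k^{-1}\theta_y\langle\alpha,\eta\rangle+O(k^{-2})$. Green's formula gives, for $\varphi,\varphi'\in K$,
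\[
 Q(\varphi,\varphi'):=\int\varphi'\,T_1\varphi
 =-4\int_\gamma(\varphi_y\varphi_y'-\varphi_x\varphi_x'+\varphi\varphi')\,dx+8\theta_y\int_S\langle\alpha,\eta\rangle\varphi\varphi' .
\]
The first integral is a Wronskian of $\varphi_y$ and $\varphi'$. It is therefore the same on every circle $y=\mathrm{const}$, and equals $L$ times the mean of its integrand over $U$. The form $\eta/L$ is the harmonic part of $1_U\,dy/|U|$. By Lemma~\ref{lem:long} the mean over $U$ tends to the mean over $S$, and $\eta/L\to dy/|S|$. Together with $\int_S(\varphi_x\varphi'_x+\varphi_y\varphi'_y)=\int_S\varphi\varphi'$, this gives $Q/L\to Q_\infty$.

So $Q$ is positive definite on $K_1$ for large $L$. The operator $H_\infty$ is invertible from a complement of $K$ onto its range. Eliminating this complement leaves, on $K_1$, the matrix $k^{-1}Q$ up to terms of smaller order. The lemma follows.
\end{proof}

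We record a tail \eqref{eq:tail} by the values of its four terms at the zeros:
\begin{align*}
 X_p&=a_1e^{ik_1x_p-\kappa_1h},&Y_p&=a_2e^{-ik_2x_p-\kappa_2h},\\
 X_q&=a_2'e^{-ik_2x_q-\kappa_2h},&Y_q&=a_1'e^{ik_1x_q-\kappa_1h}.
\end{align*}
Accordingly we write $v=X+Y$, and we let $|v|$ be the norm of these four numbers. The part $X$ is nearly holomorphic and the part $Y$ is nearly antiholomorphic.

Let $\tilde u$ be given by Lemma~\ref{lem:T} for $\sigma=-[H,\chi]v$, and put
\[
 u_v=\chi v+\tilde u+\chi(N\tilde u)^\flat .
\]
This is the field on $S$ generated by the tail. Let $\partial_n$ point away from $\gamma$, and define
\[
 W_v(\varphi)=\int_{|y|=c}(\varphi\,\partial_nv-v\,\partial_n\varphi)\,dx,\qquad R(v,v')=W_{\bar v'}(u_v).
\]
The first integral does not depend on $c$ as long as $H\varphi=0$. The form $R$ measures the resonant waves that return to the layer.

\begin{proposition}
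\label{prop:force}
Put $\delta=1/k$ in case (I) and $\delta=1/L$ in case (II). After passing to a subsequence of the cylinders, there are a Hermitian form $B$ on $\C^2$ and a sign $\varrho_0=\pm1$ with $B(1,\varrho_0)\neq0$ such that
\begin{align}
 R(v,v')&=\sum_{o=p,q}(X_o\bar Y'_o+Y_o\bar X'_o)+o(1)|v||v'|,\label{eq:force1}\\
 \re R(X+Y,X-Y)&=\delta\bigl(B(X_p,X_q)-B(\bar Y_p,\bar Y_q)+o(1)|v|^2\bigr).\label{eq:force2}
\end{align}
\end{proposition}
\begin{proof}
Use the local coordinates given by $z-z_p=iw^2$ at $p$ and $z-z_q=-iw^2$ at $q$, with $U$ on the side $\im w<0$. The rotation $z\mapsto-z$ identifies the two local pictures. Near $p$ the tail $X$ is
\[
 X_p\exp\bigl(-\tfrac12(k_1+\kappa_1)w^2+\tfrac12(k_1-\kappa_1)\bar w^2\bigr).
\]
The same formula with the index $2$ holds at $q$, and the formulas for $Y$ are conjugate to these. Each boundary component of $U$ is a single saddle connection, so the tail extends as a solution to a neighbourhood of it.

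Up to an exact form, the integrand of $W_v(\varphi)$ is the closed form $-2i(v\,\partial\varphi+\varphi\,\bar\partial v)$. We move each circle to a contour that follows the real $w$-axis near the zero and elsewhere stays at a fixed distance beyond the boundary of $U$. Away from the zeros $v$ is then exponentially smaller than $|v|$. Laplace's method gives
\begin{equation}
\label{eq:laplace}
 W_v(\varphi)=-2i\sqrt{\pi/k}\sum_{o=p,q}\bigl(X_o\varphi_w(o)-Y_o\varphi_{\bar w}(o)\bigr)+O(|v|/k)
\end{equation}
for solutions $\varphi$ that are bounded near $\partial U$.

The operator $H$ has a Green function $G$ as in \eqref{eq:green}, with the same $E_j$ and with functions $\varphi_j^k\to\varphi_j$ in place of the $\varphi_j$. Formula \eqref{eq:hadamard} holds for it, and $G_0$ converges smoothly as $k\to\infty$. Write $\tilde u=u^G+u'$, where $u^G=-\int G\,[H,\chi]v$. This splits $R$ as $R^G+R'$.

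Off the support of $d\chi$ we have $u^G(P)=W_v(G(P,\cdot))$, computed on circles inside that support. Hence $R^G(v,v')$ is obtained by applying $W_v$ and $W_{\bar v'}$ to the two variables of $G$, on nested contours. Exchanging the contours changes the result by $W_{\bar v'}(v)=0$. So $R^G$ is Hermitian.

We move both contours as above, keeping them $k^{-1/2}$ apart near the zeros. The smooth part $G_0$ is handled by \eqref{eq:laplace} in each variable. In the singular part of \eqref{eq:hadamard} we put $w=s/\sqrt k$. Then $J_0-1$ and the antiholomorphic derivative of a nearly holomorphic term carry a factor $k^{-2}$. Up to $O(k^{-2}\log k)|v||v'|$, we may therefore treat the tails as holomorphic or antiholomorphic Gaussians and replace the singular part by $\frac1{2\pi}\log|s-s'|$. Since $\partial_s\partial_{\bar s'}\log|s-s'|=0$, it contributes nothing to $R^G(X,X)$. The coefficient of $X_o\bar Y'_o$ that it contributes is, up to $O(1/k)$,
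\[
 \frac{(-2i)^2}{4\pi}\iint\frac{e^{-s^2-s'^2}}{(s-s'+i0)^2}\,ds\,ds'=-\frac1\pi\sqrt{\frac\pi2}\,\bigl(-\sqrt{2\pi}\bigr)=1 .
\]
This proves \eqref{eq:force1} for $R^G$.

The present coordinates differ from those used for $C$ by the factors $e^{\pm i\pi/4}$, up to signs and a common rotation. Thus $kR^G(X,X)$ converges to
\begin{equation}
\label{eq:BI}
 -C_{pp}|X_p|^2-C_{qq}|X_q|^2\pm2\im(C_{pq}X_p\bar X_q).
\end{equation}
As $G$ is real, $kR^G(Y,Y)$ converges to the same form evaluated at $\bar Y$.

It remains to find $R'(v,v')=W_{\bar v'}(u')$. Modulo $E_1$ and $E_2$ we have
\[
 Tu'=\sum_jW_v(\varphi_j^k)E_j-(T-H)u^G .
\]
By \eqref{eq:laplace}, the Cauchy data of $u^G$ on $\gamma$ are $O(k^{-1/2}|v|)$. So the last term is $O(k^{-3/2}|v|)$. Note that $Hu'=0$ near $\partial U$, so \eqref{eq:laplace} applies to $u'$.

In case (I) we get $u'=O(k^{-3/2}|v|)$ and $R'=O(k^{-2})|v||v'|$. Since $R^G$ is Hermitian, \eqref{eq:force2} holds with $B$ given by \eqref{eq:BI}; we fix the sign by passing to a subsequence. As $\im C_{pq}\neq0$, the numbers $B(1,1)$ and $B(1,-1)$ are not both zero.

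In case (II), Lemma~\ref{lem:T} and \eqref{eq:laplace} show that, as $k\to\infty$, $R'$ converges to the Hermitian form
\[
 4\pi\sum_{i,j\geq3}Q^{ij}\Lambda_i(v)\overline{\Lambda_j(v')},\qquad
 \Lambda_i(v)=\sum_{o=p,q}\bigl(X_o\,\partial_w\varphi_i(o)-Y_o\,\partial_{\bar w}\varphi_i(o)\bigr).
\]
This form tends to zero like $1/L$, so \eqref{eq:force1} holds. The contribution of $R^G$ to \eqref{eq:force2} is $O(1/k)|v|^2$, which is now negligible. Hence \eqref{eq:force2} holds with $B(X)=4\pi\sum Q_\infty^{ij}\Lambda_i(X)\overline{\Lambda_j(X)}$, along a subsequence on which the coordinates $w$ converge. The matrix $(Q_\infty^{ij})$ is positive definite, and $\partial_w\varphi_i(p)\neq0$ for some $i\geq3$. So again $B(1,1)$ and $B(1,-1)$ are not both zero.
\end{proof}

\section{Construction of the harmonic maps}
\label{sec:construction}

Let $E_0$ be a two-form supported in $D$ with integral $1$. Let $\cE$ be the real five-dimensional space of sources spanned by $(E_0,0)$, $(0,E_j)$ and $(0,iE_j)$ for $j=1,2$, taken along $(e^{i\Theta},0)$. We first solve the harmonic map equation modulo $\cZ\oplus\cE$.

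Let $v=v_t$ be the tail of Proposition~\ref{prop:dress}(b) and let $u=u_v$. The function $\tilde u$ is $\cO(e^{-0.9kh})$ and solves $H\tilde u=0$ for $|y|\leq0.9h$. So on $U_{0.8h}$ we can write
\[
 u=v+M^{\pm1}u_0+u_\res .
\]
Here $u_0=\cO(e^{-0.9kh})$ is a non-resonant solution and $u_\res$ is the resonant part of $\tilde u$. The four coefficients of $u_\res$ are read off from $R(v,\cdot)$, so \eqref{eq:force1} gives
\begin{equation}
\label{eq:ures}
 u_\res=\cO(e^{-k(2h-|y|)}).
\end{equation}
Using a right inverse of $(\Delta,H)$ and a contraction, we find a harmonic map $f^t$ on $U_{0.8h}$ whose coordinates are $(0,u_0)+\cO(e^{-1.8kh})$. It depends continuously on $t$. Let $\chi_1$ be a cut-off equal to $0$ for $|y|\leq0.5h$ and to $1$ for $|y|\geq0.6h$.

\begin{lemma}
\label{lem:glue}
For large $k$ there is a smooth map $f\colon S\to S^3$, depending continuously on $t$, such that
\[
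 \tau(f)=Z+E,\qquad Z\in\cZ,\quad E\in\cE .
\]
Up to $\cO(e^{-1.4kh})$ in $W^{2,2}$, it equals $\cD(f^t,t)+(0,\chi_1u_\res)$ on $U_{0.7h}$ and $(e^{i\Theta},u)$ elsewhere.
\end{lemma}
\begin{proof}
On $U_{0.8h}$ consider $\cD(f^t,t)$, with $\chi_1u_\res$ added to its coordinate $u$. Outside $U_{0.7h}$ consider $(\sqrt{1-|u|^2}\,e^{i\Theta},u)$. By Proposition~\ref{prop:dress} these two maps differ on the overlap by $\cO(e^{-1.4kh})$. Interpolating between them gives a map $F$. The terms quadratic in $u$ outside $U_{0.7h}$ are $\cO(e^{-1.4kh})$, and by \eqref{eq:ures} so is the error caused by $\chi_1u_\res$. Hence
\[
 \tau(F)\in\cE+\cO(e^{-1.4kh}).
\]

We claim that the linearization $\cL\colon W^{2,2}\to L^2$ at $F$ has a right inverse modulo $\cZ\oplus\cE$ of norm $\cO(1)$. The operator $\cL$ is the Laplacian of a fixed smooth metric plus lower order terms whose coefficients, with their derivatives, are $\cO(1)$. Finitely many applications of $(\Delta-1)^{-1}$ therefore reduce the problem to a source $\sigma$ that is $\cO(1)$ in a given $C^s$-norm.

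Solve on $U_{0.8h}$ by Lemma~\ref{lem:local}, and cut off the solution in $0.7h\leq|y|\leq0.8h$. Up to an exponentially small error, the remaining source is supported outside $U_{0.7h}$. We solve $(\Delta\vartheta,Hu')=\text{source}$ on $S\setminus\gamma$, modulo $\cE$. For $u'$ we impose the transmission condition and use Lemma~\ref{lem:T}. For $\vartheta$ we impose the constant jump $2\e'(\vartheta)$, which is an $O(1/k)$ perturbation of the Laplace equation on $S$. Both solutions are $\cO(1)$.

The resonant part of $u'$ is $\cO(e^{-0.3kh})$ on $U_{0.4h}$, and we cut it off in $0.3h\leq|y|\leq0.4h$. On $U_{0.6h}$ the rest has the form $(\vartheta_0\pm\e'(\vartheta_0),M^{\pm1}u_0')$ for a Jacobi field $(\vartheta_0,u_0')$ of $\fo$. On $U_{0.3h}$ we replace it by the Jacobi field of Proposition~\ref{prop:dress}(c), and we interpolate in the same two annuli. Outside $U_{0.3h}$, the coefficients of $\cL$ differ from those of $(\Delta,H)$ by $\cO(e^{-0.3kh})$. So the total error is $\cO(e^{-0.3kh})$, and a Neumann series proves the claim.

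We take the right inverse whose image is orthogonal to the kernel, which depends continuously on $t$. The nonlinear part of $\xi\mapsto\tau(F\exp\xi)$ satisfies quadratic estimates from $W^{2,2}$ to $L^2$ with constants $\cO(1)$. A contraction gives $f=F\exp\xi$ with $\xi=\cO(e^{-1.4kh})$, and $f$ is smooth by elliptic regularity.
\end{proof}

For a tangent vector $\dot t$, let $\dot v$ be the corresponding variation of $v_t$. Let $J_{\dot t}$ be the derivative of $\cD(f^t,t)$ in its second argument only. It is an exact Jacobi field along the harmonic map $\cD(f^t,t)$.

\begin{lemma}
\label{lem:pairing}
For bounded $\dot t$ we have $\int\langle Z,J_{\dot t}\rangle=-\re R(v,\dot v)+\cO(e^{-2.1kh})$. If this integral vanishes for all $\dot t$ in a fixed complement of the vector $it$, then $f$ is harmonic.
\end{lemma}
\begin{proof}
On $U_{0.7h}$ write $f=\cD(f^t,t)\exp\xi$, so that $\xi=\cO(e^{-1.3kh})$. There $Z=\tau(f)=\cL\xi+\cO(e^{-2.6kh})$. Green's formula turns $\int\langle\cL\xi,J_{\dot t}\rangle$ into a Wronskian on $|y|=0.7h$. On these circles
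\[
 \xi=(0,u_\res)+\cO(e^{-1.4kh}),\qquad J_{\dot t}=(0,\dot v)+\cO(e^{-0.9kh}),\qquad\dot v=\cO(e^{-0.7kh}).
\]
So the Wronskian is $-\re W_{\bar{\dot v}}(u_\res)+\cO(e^{-2.1kh})$, and $W_{\bar{\dot v}}(u_\res)=R(v,\dot v)$.

The energy is invariant under $SO(4)$, so $\tau(f)$ is $L^2$-orthogonal to every Killing field of $S^3$ along $f$. Five Killing fields restrict on the great circle to $(1,0)$, $(0,\varphi_j)$ and $(0,i\varphi_j)$ for $j=1,2$. They give $\|E\|\lesssim\|Z\|$. The remaining Killing field rotates $f_2$, and this rotation acts on $\cD(\fo,t)$ by $t\mapsto e^{is}t$. So this field equals $J_{it}+\cO(e^{-0.9kh})$ on the support of $Z$, and it is $\cO(e^{-0.9kh})$ on $D$. Hence $\int\langle Z,J_{it}\rangle=\cO(e^{-0.9kh}\|Z\|)$. If the other three pairings vanish, then $\|Z\|\lesssim e^{-0.9kh}\|Z\|$. Thus $Z=0$ and $E=0$.
\end{proof}

\begin{proof}[Proof of the theorem]
By Proposition~\ref{prop:dress}(b), the products $\Pi_1=X_p\bar Y_q$ and $\Pi_2=X_q\bar Y_p$ are independent of $t$, and they are comparable to $k^{-2}e^{-2kh}$ in modulus. By \eqref{eq:dirichlet},
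\[
 \Pi_1/\Pi_2=(1+o(1))\,e^{i(k_1-k_2)(z_p-z_q)}=1+o(1).
\]
We divide $X$ and $Y$ by $|\Pi_1|^{1/2}$, so that $|\Pi_1|=1$, and use $X_p,X_q$ as coordinates in place of $t$. Consider the three-dimensional box
\[
 X=(s,s\varrho),\qquad\bar Y=\Bigl(\frac{\Pi_2}{s\varrho},\frac{\Pi_1}s\Bigr),\qquad\tfrac12\leq s\leq2,\quad|\varrho-\varrho_0|\leq c .
\]
Here $c<1/2$ is so small that $B(1,\varrho)\neq0$ on the box. The corresponding values of $t$ stay in a compact subset of $(\C\setminus0)^2$, and the box is transverse to $it$. After this normalization, the error in Lemma~\ref{lem:pairing} is exponentially small.

For a variation $\dot\varrho$, formula \eqref{eq:force1} gives
\[
 \re R(v,\dot v)=\re\bigl(\dot\varrho\,\Pi_1(1-\varrho^{-2})\bigr)+o(1)|\dot\varrho| .
\]
For the variation $s\partial_s$ we have $\dot v=X-Y$. Since $B(1/\varrho,1)=|\varrho|^{-2}B(1,\varrho)$, formula \eqref{eq:force2} gives
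\[
 \delta^{-1}\re R(v,\dot v)=\bigl(s^2-s^{-2}|\varrho|^{-2}\bigr)B(1,\varrho)+o(1).
\]
So, after an invertible linear change, the three pairings of Lemma~\ref{lem:pairing} form a continuous map on the box that differs by $o(1)$ from
\[
 (\varrho,s)\mapsto\Bigl(1-\varrho^{-2},\ \bigl(s^2-s^{-2}|\varrho|^{-2}\bigr)B(1,\varrho)\Bigr)\in\C\times\R .
\]
The only zero of this map in the box is $(\varrho_0,1)$, and it is non-degenerate. Fix a cylinder with $L$ large. By the Brouwer degree, for every large $m$ the three pairings have a common zero. The corresponding map $f$ is harmonic.

As $m\to\infty$, these maps converge on $D$ to a non-constant map into a great circle, in $W^{2,2}$ and hence smoothly. So their Hopf differentials do not vanish, and they are non-conformal.

Suppose that $\re(c_1f_1+c_2f_2)=0$ with $|c_1|^2+|c_2|^2=1$. Restricting to $D$ gives $c_1=\cO(e^{-0.9kh})$. On the circle $y=h/2$ we have $f_2=v+\cO(e^{-0.9kh})$. Since $k_1\neq k_2$, the coefficient of $e^{ik_1x}$ in $\re(c_2v)$ is $\frac12c_2a_1e^{-\kappa_1h/2}$. Hence $c_2=\cO(e^{-0.4kh})$, a contradiction. So $f$ is linearly full.

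Finally, suppose that the energies are bounded along a subsequence. By~\cite{su} a further subsequence converges smoothly away from finitely many points, and so near some point of $\gamma$. On the circle $y=n\log k/k$, Proposition~\ref{prop:dress}(b) gives $f_2=v+O(k^{c-2n})$ with $c$ independent of $n$. Fix $n>c+1$ and a non-negative bump function $\psi(x)$ supported near that point. On this circle $|\int\psi f_2e^{-ik_1x}dx|$ is comparable to $k^{-1-n}$. Smooth convergence would make it decay faster than every power of $k$. Therefore the energies tend to infinity.
\end{proof}

\begin{remarks}
\begin{enumerate}
\item Since their energies are unbounded, the maps fall into infinitely many congruence classes, even up to automorphisms of $S$. A general surface of genus $g\geq2$ covers no other surface of positive genus. On such a surface none of the maps is a pull-back from lower genus.
\item The constructions of~\cite{dvv} apply to these maps. On the universal cover, each of them determines an $H$-surface in $\R^3$ and an almost complex surface in $S^3\times S^3$ whose holomorphic differential is not identically zero. We do not claim that these surfaces close up, nor that our maps are immersions.
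\end{enumerate}
\end{remarks}

\end{document}
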